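# The optimal Bochner–Riesz exponents for planar convex domains of given affine dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the smallest critical Bochner–Riesz exponent on $L^q(\mathbb R^2)$, $2\le q\le\infty$, among convex domains of affine dimension $\kappa$. It equals $\max\{0,\frac{3\kappa}4-\frac{1+\kappa}q,\kappa-\frac2q\}$. We also identify all optimal exponent profiles as functions of $q$. The main ingredient is an $L^{1+s}$ bound for the Nikodym maximal operator with $s$-dimensional regular directions, valid for every $s\in(0,1]$. This bound answers a question of Orponen and Roy.

## 1. Introduction

A *convex domain* is a bounded open convex set $\Omega\subset\mathbb R^2$ containing $0$. Let $\rho$ be its Minkowski functional, and let $B^\alpha_\Omega$ be the operator with Fourier multiplier $(1-\rho)_+^\alpha$. A *$\delta$-cap* is the set of points of $\partial\Omega$ at distance less than $\delta$ from a supporting line. Let $N(\Omega,\delta)$ be the least number of $\delta$-caps covering $\partial\Omega$. The *affine dimension* is
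$$\kappa_\Omega=\limsup_{\delta\to0}\frac{\log N(\Omega,\delta)}{\log(1/\delta)}\in[0,\tfrac12].$$
By duality we consider only $2\le q\le\infty$. Put
$$\alpha_\Omega(q)=\inf\{\alpha>0: B^\alpha_\Omega\text{ is bounded on }L^q\},$$
and let $p_\Omega$ be the supremum of the $q$ for which $B^\alpha_\Omega$ is bounded on $L^q$ for all $\alpha>0$.

### Previous results

* Seeger and Ziesler [SZ] proved $\alpha_\Omega(q)\le\kappa_\Omega(1-4/q)_+$ for every domain, with equality for some domains of each dimension.
* Cladek [Cl] constructed domains of small dimension with better bounds. She also proved that $p_\Omega\le2/\kappa_\Omega$ always.
* Roy [R, Theorem 1.3] constructed, for integers $m\ge2$, $\kappa\in(\frac1{2m+2},\frac1{2m}]$ and $\varepsilon>0$, a domain of dimension $\kappa$ with
$$\alpha_\Omega(q)\le\kappa\max\Big\{0,\ \tfrac12-\tfrac2q,\ \tfrac12+\tfrac1{4m}-\tfrac5{2q},\ 1-\tfrac{3m+1}q\Big\}+\varepsilon.\tag{1.1}$$
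For every $\kappa\in(0,\frac12)$ he also obtained a domain with $\alpha_\Omega(3/\kappa)\le\kappa(\frac12-\frac\kappa3)+\varepsilon$, and interpolated this with $q=4$ and $q=\infty$ [R, Theorem 1.4]. He asked whether the Seeger–Ziesler bound is sharp for all domains of dimension $\frac12$.
* Orponen and Roy [OR] found the first domain of positive dimension with $p_\Omega>4$. It has $\kappa_\Omega=\frac16$ and $p_\Omega\ge6$. In that dimension they also obtained domains with
$$\alpha_\Omega(q)\le\tfrac16\max\Big\{0,\ \tfrac23-\tfrac4q,\ 1-\tfrac{10}q\Big\}+\varepsilon.\tag{1.2}$$

### New results

Fix $0<\kappa\le\frac12$. Put $a_*=(2-\kappa)/3$ and
$$\Psi_a(q)=\max\Big\{0,\ \frac\kappa2-\frac{\kappa+a}q,\ \kappa-\frac{2+\kappa-a}q\Big\}.$$

**Theorem 1.**

(i) For every $a\in[\kappa,a_*]$ there is a convex domain $\Omega$ with $\kappa_\Omega=\kappa$ such that $B_\Omega^\alpha$ is bounded on $L^q$ whenever $2\le q\le\infty$ and $\alpha>\Psi_a(q)$. Moreover $\alpha_\Omega=\Psi_a$ on $[2,\infty]$.

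(ii) For every convex domain $\Omega$ with $\kappa_\Omega=\kappa$ there is $a\in[\kappa,a_*]$ such that $\alpha_\Omega\ge\Psi_a$ on $[2,\infty]$.

**Corollary 2.** For $0<\kappa\le\frac12$ and $2\le q\le\infty$,
$$\min_{\kappa_\Omega=\kappa}\alpha_\Omega(q)=\max\Big\{0,\ \frac{3\kappa}4-\frac{1+\kappa}q,\ \kappa-\frac2q\Big\},\qquad \max_{\kappa_\Omega=\kappa}p_\Omega=\frac{4(1+\kappa)}{3\kappa}.$$
Every domain of dimension $\frac12$ has $\alpha_\Omega(q)=(\frac12-\frac2q)_+$, which answers Roy's question affirmatively.

*Proof.* The last two terms of $\Psi_a(q)$ have average $\frac{3\kappa}4-\frac{1+\kappa}q$, and the last is at least $\kappa-\frac2q$. The minimum is attained when $a$ is the point of $[\kappa,a_*]$ nearest to $1-\kappa q/4$. The maximum is attained at $a=a_*$. For $\kappa=\frac12$ the lower bound equals the upper bound of [SZ]. ∎

For any one $a\in(\kappa,\frac12)\cap[\kappa,a_*]$, the domain in (i) strictly improves both of Roy's theorems at every $4<q<\infty$. For $\kappa=\frac16$ and $a\in[\frac13,\frac12)$ it strictly improves (1.2) at every $6<q<\infty$. In dimension $\frac16$ the best value of $p_\Omega$ is $28/3$, and $p_\Omega\ge6$ is possible exactly when $\kappa_\Omega\le2/7$. We make no claim at the endpoint $\alpha=\alpha_\Omega(q)$.

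Call $\Theta\subset\mathbb R$ *$(s,C_0)$-regular* if, for all $0<r\le R$, its intersection with any interval of length $R$ can be covered by at most $C_0(R/r)^s$ intervals of length $r$. Define
$$M_\delta f(z)=\sup_{t\in\Theta}\frac1{4\delta}\int_{|x|\le1}\int_{|y|\le\delta}|f(z+(x,tx+y))|\,dy\,dx.$$

**Theorem 3.** Let $0<s\le1$ and let $\Theta\subset[0,1]$ be $(s,C_0)$-regular. Then $\|M_\delta f\|_{1+s}\lesssim_\varepsilon\delta^{-\varepsilon}\|f\|_{1+s}$ for all $\varepsilon>0$ and $0<\delta\le1$.

For $s\ge\frac12$ this is due to Orponen and Roy, who need only that $\Theta$ has quasi-Assouad dimension at most $s$. They showed that this weaker hypothesis can be insufficient when $s<\frac12$, and asked whether the bound then holds for Ahlfors regular sets, or in terms of Assouad dimension [OR, §1.1]. Theorem 3 shows that it does.

### Tools and sources of ideas

Apart from textbook facts we use three results.

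* **(E1)** (Bourgain [B].) For $2\le p<\infty$, every set $\{0,\dots,L-1\}$ contains a set $D$ with $|D|\ge c_pL^{2/p}$ and $\|\sum_{d\in D}c_de^{idx}\|_{L^p[0,2\pi]}\le C_p\|c\|_2$ for all coefficients $c$.
* **(E2)** (Rubio de Francia [RdF].) If $P_W$ are the Fourier projections to strips $W\times\mathbb R$, where the intervals $W$ have bounded overlap, then $\|(\sum|P_Wf|^2)^{1/2}\|_q\lesssim\|f\|_q$ for $2\le q<\infty$.
* **(E3)** ([SZ]; see also [Cl, Proposition E].) For every convex domain and every $\zeta\in C_c^\infty(\frac12,2)$, the inverse Fourier transform of $\zeta((1-\rho)/\delta)$ has $L^1$ norm $O_\varepsilon(\delta^{-\kappa_\Omega-\varepsilon})$ as $\delta\to0$.

The reduction to a square function and a maximal function is Córdoba's, as adapted in [SZ, Cl]. Cantor sets built from (E1) appear in [ŁW, R]. The domains in [Cl, R] are inscribed in a parabola, whereas we choose positions and slopes from two different Cantor sets.

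The proof of Theorem 3 combines Dolgopyat's method in the form of Dyatlov and Jin [DJ], the phase-space branching function of Cohen, Pohoata and Zakharov [CPZ], and the high–low method [GSW]. It was motivated by the work of Orponen–Shmerkin [OS] and Cohen–Shmerkin–Wang–Zakharov [CSWZ], who show that Ahlfors regular direction sets of any positive dimension satisfy Marstrand's theorem. Their main incidence theorems assume that the directions through each point are spread out, while a maximal function may select arbitrary subsets of $\Theta$. We do not use those theorems.

We write $\hat f(\xi)=\int f(x)e^{-ix\cdot\xi}dx$. The *spectrum* of $f$ is the support of $\hat f$. The notation $A\lessapprox B$ means $A\le C_\varepsilon\delta^{-\varepsilon}B$ for every $\varepsilon>0$.

## 2. The lower bound: proof of Theorem 1(ii)

**Choice of caps.** Cover $\partial\Omega$ by finitely many compact arcs. We arrange that each, after a rotation, lies in the interior of a Lipschitz convex graph $\xi_2=\gamma(\xi_1)$ contained in $\partial\Omega$, with $\Omega$ above it.

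For one such arc, consider the pairs $(u,t)$ where $t$ is the slope of a supporting line at $(u,\gamma(u))$. They form a bounded continuous curve along which both coordinates are nondecreasing. Cut it at successive points $(u_j,t_j)$ with $(u_{j+1}-u_j)(t_{j+1}-t_j)=\delta$, leaving a last piece where this product is at most $\delta$. Then
$$0\le\gamma(u)-\gamma(u_j)-t_j(u-u_j)\le\delta\qquad(u_j\le u\le u_{j+1}).\tag{2.1}$$
So each piece lies in a $2\delta$-cap, and there are at least $N(\Omega,2\delta)$ pieces altogether. Apart from the last pieces, $\delta\lesssim u_{j+1}-u_j\lesssim1$.

By pigeonholing, along a sequence $\delta\to0$, one fixed arc has $N=\delta^{-\kappa+o(1)}$ such pieces with $\ell\le u_{j+1}-u_j\le2\ell$, for some $\ell=\ell(\delta)$. We keep only these. Their slopes $t_j$ are bounded and $\delta/(2\ell)$-separated, so $N\delta\lesssim\ell\lesssim1$. Along a subsequence, $\ell=\delta^{1-a+o(1)}$ with $\kappa\le a\le1$. This $a$ does not depend on $q$ or $\alpha$.

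**Wave packets.** Fix $\alpha>0$, and fix $\psi\in C_c^\infty(-1,1)$ with $\hat\psi\ge0$ and $\hat\psi(0)>0$. Put
$$z_j=(u_j,\gamma(u_j)),\qquad A_j\eta=\ell\eta_1(1,t_j)+\delta\eta_2(0,1),\qquad \mu_j(\eta)=\delta^{-\alpha}(1-\rho(z_j+A_j\eta))_+^\alpha.$$
In $\Omega$ we have $1-\rho\approx\operatorname{dist}(\cdot,\partial\Omega)$. Since $\eta_2=0$ is a supporting line, $\mu_j(\eta)\lesssim(\eta_2)_+^\alpha$ everywhere. By (2.1), $\mu_j\gtrsim1$ on $[0,1]\times[2,3]$. Hence $g_j(y)=\int\mu_j(\eta_1,y)\hat\psi(\eta_1)\,d\eta_1$ belongs to the fixed class
$$\mathcal G=\{g:\ 0\le g(y)\le Cy_+^\alpha\text{ on }\mathbb R,\ \ g\ge c\text{ on }[2,3]\}.$$

For each $g\in\mathcal G$ there is $\phi\in C_c^\infty(1,2)$ with $\int g\hat\phi\ne0$. Suppose not, and take a nonzero $\phi_0\in C_c^\infty(1,\frac32)$. Testing with translates of $\phi_0$ shows that the Fourier transform of $g\hat\phi_0$ vanishes on $(0,\frac12)$. This transform is holomorphic in a half-plane and continuous up to the boundary, because $g\hat\phi_0\in L^1[0,\infty)$. It therefore vanishes identically. As $\hat\phi_0\neq0$ almost everywhere, we get $g=0$, a contradiction.

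The class $\mathcal G$ is weak-* compact. So there is a fixed finite subset of $C_c^\infty(1,2)$ from which we can choose $\phi_j$ with $|\int g_j\hat\phi_j|\gtrsim1$. Let
$$f_j(x)=e^{iz_j\cdot x}\,\psi(\ell(x_1+t_jx_2))\,\phi_j(\delta x_2).$$
Then
$$B^\alpha_\Omega f_j(x)=\frac{\delta^\alpha e^{iz_j\cdot x}}{4\pi^2}\int\mu_j(\eta)\hat\psi(\eta_1)\hat\phi_j(\eta_2)e^{i\eta\cdot A_j^Tx}\,d\eta.$$
The integral is uniformly Lipschitz in $A_j^Tx$, and it has modulus $\gtrsim1$ at $x=0$. Thus, for a small constant $c'$,
$$|B_\Omega^\alpha f_j(x)|\gtrsim\delta^\alpha\qquad(|x|\le c'/\ell).\tag{2.2}$$
On the support of $f_j$ we have $|t_j+x_1/x_2|\le\delta/\ell$. So these supports have bounded overlap, and for unimodular $c_j$,
$$\Big\|\sum c_jf_j\Big\|_q\lesssim(N/\ell\delta)^{1/q}.$$

**Two tests.** Suppose $B_\Omega^\alpha$ is bounded on $L^q$. Random signs and (2.2) give
$$\delta^\alpha N^{1/2}\ell^{-2/q}\lesssim(N/\ell\delta)^{1/q},\qquad\text{so}\qquad\alpha\ge\frac\kappa2-\frac{\kappa+a}q.$$
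Next choose $c_j$ so that every $c_jB_\Omega^\alpha f_j(0)$ is positive. The output has spectrum in $\overline\Omega$, so Bernstein's inequality gives
$$\delta^\alpha N\lesssim(N/\ell\delta)^{1/q},\qquad\text{so}\qquad\alpha\ge\kappa-\frac{2+\kappa-a}q.$$
Hence $\alpha_\Omega\ge\Psi_a$. At $a=a_*$ the third term of $\Psi_a$ is twice the second, and the third term increases with $a$. So if $a>a_*$, then $\Psi_a\ge\Psi_{a_*}$ and we may replace $a$ by $a_*$. ∎

## 3. An uncertainty principle

**Lemma 4.** Given $\varepsilon>0$, $s\in(0,1]$ and $C_0$, there are an integer $m\ge2$ and $c>0$ with the following property. Let $0<h<1$, and let $\mathcal X,\mathcal T\subset[-R,R]$ be $h$-separated, with $\mathcal T$ being $(s,C_0)$-regular. Suppose
$$|\mathcal X||\mathcal T|^{1/s}\ge h^{-1-\varepsilon},\qquad h^{-1+1/m}\le|\xi|\le h^{-1}.$$
Then the matrix $(e^{i\xi xt})_{x\in\mathcal X,t\in\mathcal T}$ has $\ell^2$ operator norm at most $C(\varepsilon,s,C_0,R)\,h^c(|\mathcal X||\mathcal T|)^{1/2}$.

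*Proof.* In this proof $q\ge2/s$ is a large auxiliary exponent, and $p\in(1,2]$ is defined by $1-\frac1p=\frac1{sq}$. We show that for $1\le|\xi|\le h^{-1}$, with no assumption on cardinalities,
$$\Big\|\sum_{t\in\mathcal T}c_te^{i\xi xt}\Big\|_{\ell^q(\mathcal X)}^q\lesssim h^{-1-\varepsilon/4}(h|\xi|)^{-1/s}\|c\|_p^q.\tag{3.1}$$
This suffices. Indeed, for $m\ge4/(s\varepsilon)$, Hölder's inequality then bounds the operator norm by a constant times
$$(|\mathcal X||\mathcal T|)^{1/2}\Big(\frac{h^{-1-\varepsilon/2}}{|\mathcal X||\mathcal T|^{1/s}}\Big)^{1/q}\le h^{\varepsilon/(2q)}(|\mathcal X||\mathcal T|)^{1/2}.$$

By splitting, translating and conjugating, we may assume in (3.1) that $\mathcal X,\mathcal T\subset[0,1)$ and $\xi>0$. Put $C_2=\max\{e^{10/s},3(2C_0)^{1/s}\}$. Fix an integer $M\ge4$ with $M^{\varepsilon/4}\ge C_2$, and define $k$ by $M^{k-2}<\xi\le M^{k-1}$.

For half-open $M$-adic intervals $I,J\subset[0,1)$, let $t_J$ be the left endpoint of $J$ and set
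$$f_J(x)=\sum_{t\in\mathcal T\cap J}c_te^{i\xi x(t-t_J)},\qquad N(I,J)=\sup_{x\in I}\max\Big\{|f_J(x)|,\frac{|f_J'(x)|}{2\xi|J|}\Big\}.$$
We claim that if $q$ is large in terms of $M$, and $|I||J|=M^{1-k}$, then
$$\sum_{I'}N(I',J)^q\le C_2M\Big(\sum_{J'}N(I,J')^p\Big)^{q/p}.\tag{3.2}$$
Here $I'$ and $J'$ run over the children of $I$ and $J$.

Put $\nu_{J'}=N(I,J')$. By homogeneity assume $\sum\nu_{J'}=1$. Since $f_J=\sum_{J'}e^{i\xi x(t_{J'}-t_J)}f_{J'}$, on $I$ we have
$$|f_J|\le1,\qquad\frac{|f_J'|}{2\xi|J|}\le\frac12+\frac1M\le\frac34.\tag{3.3}$$
Let $H=\sum\nu_{J'}\ln(1/\nu_{J'})$. Jensen's inequality gives $\sum\nu_{J'}^p\ge e^{-(p-1)H}$. So the right side of (3.2) is at least $C_2Me^{-H/s}$.

*Case 1: at most 20 children have $\nu_{J'}\ge M^{-2}$.* Then $H\le20/e+2(\ln M)/M\le10$. The left side of (3.2) is at most $M$ by (3.3), so (3.2) holds.

*Case 2: more than 20 children have $\nu_{J'}\ge M^{-2}$.* Choose two of them, $J_1$ and $J_2$, with $d=t_{J_1}-t_{J_2}\ge20|J|/M$. Call their weights $\nu_1,\nu_2$, and put $W=f_{J_1}\overline{f_{J_2}}/(\nu_1\nu_2)$. On $I$ we have $|W|\le1$ and $|W'|\le4\xi|J|/M\le\xi d/5$.

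Suppose $x\in I$ and $|f_J(x)|>1-\sigma$, where $0<\sigma<\frac14$. Then the two terms of $f_J(x)$ coming from $J_1,J_2$ have a sum of modulus greater than $\nu_1+\nu_2-\sigma$. With $w=e^{i\xi dx}W(x)$, this implies $\nu_1\nu_2(1-\operatorname{Re}w)\le\sigma$. Hence
$$|W(x)-e^{-i\xi dx}|=|w-1|\le M^2\sqrt{2\sigma}.$$
Suppose there are two such points $x,x'$ with $|x-x'|\ge|I|/M$. Then $\omega=\xi d|x-x'|$ lies in $[20M^{-3},1]$, and
$$\omega/2\le|e^{i\omega}-1|\le\omega/5+2M^2\sqrt{2\sigma}.$$
This is impossible if $\sigma=\sigma(M)$ is small. By (3.3), at most two children $I'$ therefore have $N(I',J)>1-\sigma$. The left side of (3.2) is then at most $2+M(1-\sigma)^q\le3$ for large $q$. At most $2C_0M^s$ children $J'$ meet $\mathcal T$, so $e^H\le2C_0M^s$, and the right side is at least $3$. This proves (3.2).

For $0\le j\le k$, set
$$S_j=\Big(\sum_{|J|=M^{j-k}}\Big(\sum_{|I|=M^{-j}}N(I,J)^q\Big)^{p/q}\Big)^{1/p}.$$
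By (3.2) and Minkowski's inequality, $S_{j+1}^q\le C_2MS_j^q$. Thus $S_k^q\lesssim\xi^{1+\varepsilon/4}S_0^q$.

An interval of length $M^{-k}$ contains $O((h\xi)^{-1})$ points of $\mathcal X$ or of $\mathcal T$. So the left side of (3.1) is $\lesssim(h\xi)^{-1}S_k^q$. Also $N(I,J)\le\sum_{t\in\mathcal T\cap J}|c_t|$, so Hölder's inequality gives $S_0^q\lesssim(h\xi)^{-1/s}\|c\|_p^q$. This proves (3.1). ∎

## 4. Proof of Theorem 3

**Proposition 5.** Let $\delta=2^{-n}$ and $E\subset\delta\mathbb Z\cap[0,1]$. For each $b\in E$ choose a slope $t(b)\in\Theta$ and a set $X_b\subset\delta\mathbb Z\cap[-1,1]$ with exactly $\Lambda$ elements. Then the points $(x,b+t(b)x)$, for $b\in E$ and $x\in X_b$, meet $\gtrapprox|E|\Lambda(\delta\Lambda)^s$ dyadic $\delta$-squares.

We first deduce Theorem 3, where we may assume $\delta$ is dyadic. For $\Gamma\ge0$ constant on $\delta$-squares, put
$$\mathcal M\Gamma(b)=\sup_{t\in\Theta}\ \delta\sum_{x\in\delta\mathbb Z\cap[-1,1]}\Gamma(x,b+tx),\qquad b\in\delta\mathbb Z\cap[0,1].$$
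Proposition 5 gives $\lambda^{1+s}\delta\,\#\{b:\mathcal M\Gamma(b)\ge\lambda\}\lessapprox\int\Gamma$ when $\Gamma$ is an indicator function. For general $\Gamma$, decompose the values dyadically; those below $\delta^3\max\Gamma$ contribute negligibly. With logarithmic losses we obtain $\delta\sum_b\mathcal M\Gamma(b)^{1+s}\lessapprox\int\Gamma^{1+s}$.

On each $\delta$-square in $[-3,3]^2$, let $\Gamma$ be the average of $|f|$ over the concentric square of side $20\delta$, and let $\Gamma=0$ elsewhere. This gives
$$\int_0^1M_\delta f(0,y)^{1+s}dy\lessapprox\int_{[-C,C]^2}|f|^{1+s}.$$
Integrating this inequality over all translates of $f$ proves Theorem 3.

Now suppose Proposition 5 fails. Then for some $\varepsilon_0>0$ there are configurations, with $n\to\infty$, that meet at most $\delta^{\varepsilon_0}|E|\Lambda(\delta\Lambda)^s$ squares. Let
$$\mathcal S=\{(x,t(b),b):b\in E,\ x\in X_b\}.$$
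We pass freely to subsequences so that the countably many limits below exist.

### 4.1. The branching function

For $u\ge0$, let $z_u$ denote the real number $z$ rounded down to $2^{-\lfloor un\rfloor}\mathbb Z$. Call $\mathbf p=(u,v,w)\in[0,\infty)^3$ *admissible* if $w\le u+v$. The *$\mathbf p$-cells* are the nonempty fibres in $\mathcal S$ of
$$\pi_{\mathbf p}(x,t,b)=(x_u,\ t_v,\ (b+tx_u)_w).$$
Call two triples *$\mathbf p$-close* if
$$|x-x'|\lesssim\delta^u,\qquad|t-t'|\lesssim\delta^v,\qquad|(b-b')+(t-t')x|\lesssim\delta^w.$$
Since $w\le u+v$, moving $x$ by $O(\delta^u)$ in the last condition only changes the constant. Hence closeness is symmetric and transitive up to constants. Triples in one $\mathbf p$-cell are $\mathbf p$-close, and the triples $\mathbf p$-close to a given one meet $O(1)$ $\mathbf p$-cells. If $\mathbf p\le\mathbf p'$ coordinatewise, it follows that:

* a $\mathbf p$-cell meets $O(\delta^{-|\mathbf p'-\mathbf p|_1})$ $\mathbf p'$-cells;
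* the union of these $\mathbf p'$-cells meets $O(1)$ $\mathbf p$-cells.

We next make the cells uniform in size. Given $k$ maps $\pi$ on $\mathcal S$, let $L=(1+\log_2|\mathcal S|)^k$. By pigeonholing there are numbers $d_\pi$, and a subset of at least $|\mathcal S|/L$ elements, whose $\pi$-fibres in $\mathcal S$ have size in $[d_\pi,2d_\pi)$ for each $\pi$. From this subset repeatedly delete any fibre whose current size is below $d_\pi/(2kL)$. There are at most $|\mathcal S|/d_\pi$ relevant $\pi$-fibres, so at least $|\mathcal S|/(2L)$ elements survive.

Apply this to the first $k$ rational admissible $\mathbf p$, with $k\to\infty$ slowly, and rename the surviving set $\mathcal S$. Now $|\mathcal S|=\delta^{o(1)}|E|\Lambda$, and for each rational $\mathbf p$ all $\mathbf p$-cells have the same size up to a factor $\delta^{o(1)}$.

Let $H$ denote base-2 Shannon entropy for the uniform measure on $\mathcal S$. For rational parameters define
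$$F(\mathbf p)=\lim\frac{\log_2\#\{\mathbf p\text{-cells}\}}n=\lim\frac{H(\pi_{\mathbf p})}n,\qquad A(u)=\lim\frac{H(x_u\mid b)}n.$$
Both functions are nondecreasing and Lipschitz, so they extend to real parameters. We have $A(0)=0$ and $0\le A'\le1$ almost everywhere. For rational $\mathbf p\le\mathbf p'$, uniformity and the second bullet give
$$\text{every $\mathbf p$-cell meets }\delta^{F(\mathbf p)-F(\mathbf p')+o(1)}\ \ \mathbf p'\text{-cells}.\tag{4.1}$$

Let $u\le u'$ and $w\le u+v$. The variables $\pi_{u',v,w}$ and $(\pi_{u,v,w},x_{u'})$ determine each other up to $O(1)$ choices. Also $\pi_{u,v,w}$ is a function of $(x_u,b)$, so $H(x_{u'}\mid\pi_{u,v,w})\ge H(x_{u'}\mid x_u,b)$. Therefore
$$F(u',v,w)-F(u,v,w)\ge A(u')-A(u).\tag{4.2}$$

Define
$$G(u,v)=F(u,v,u+v),\qquad D(u,v)=G(u,v)-u-v-A(u),\qquad\Phi(u)=\min_{0\le v\le1-u}D(u,v).$$
The function $\Phi$ is Lipschitz on $[0,1]$. We shall prove
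$$\Phi'(u)\ge-s(1-A'(u))\quad\text{for almost every }u\in(0,1).\tag{4.3}$$

Let us check that this gives a contradiction. We have $H(b)\le\log_2|E|$ and $H(x\mid b)\le\log_2\Lambda$, and the sum of these entropies is $\log_2|\mathcal S|$. So both bounds are equalities up to $o(n)$. With $H_0=\lim n^{-1}\log_2|E|$, our assumption on the number of squares reads
$$G(1,0)\le H_0+A(1)-s(1-A(1))-\varepsilon_0.$$
That is, $\Phi(1)\le H_0-1-s(1-A(1))-\varepsilon_0$.

On the other hand, a $(0,v,v)$-cell with $v\le1$ contains $O(\delta^{v-1})$ values of $b$. So $G(0,v)\ge H_0-1+v$, and $\Phi(0)\ge H_0-1$. These two bounds contradict the integral of (4.3).

### 4.2. Two ways to move

Fix a step $r>0$ and define
$$d_x(u,v)=F(u+r,v,u+v)-G(u,v),\qquad d_t(u,v)=F(u,v+r,u+v)-G(u,v).$$
These are the limiting normalized conditional entropies of $x_{u+r}$ and of $t_{v+r}$ given $\pi_{u,v,u+v}$. They lie in $[0,r]$. Because conditioning decreases entropy, $d_x$ is nonincreasing in $v$ and $d_t$ is nonincreasing in $u$. So
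$$e_1=d_x(u,v)-d_x(u,v+r),\qquad e_2=d_t(u,v)-d_t(u+r,v)$$
are nonnegative. Put $e(u,v)=e_1+e_2$.

By (4.2), $d_x(u,v)\ge A(u+r)-A(u)$ for every $v$. By definition,
$$G(u+r,v)+d_t(u+r,v)=F(u+r,v+r,u+v+r)=G(u,v+r)+d_x(u,v+r).\tag{4.4}$$
Together these give the *diagonal move*
$$D(u+r,v)\ge D(u,v+r)-d_t(u+r,v).\tag{4.5}$$
When $d_t$ is large we use the following *horizontal move* instead.

**Lemma 6.** For every $\varepsilon>0$ there are an integer $m\ge2$ and a constant $C_1$, independent of $u,v,r$, such that the following holds with $\tau=r/m$. If
$$d_x(u,v)+d_t(u,v)/s>(1+\varepsilon)r,$$
then $D(u+r,v)\ge D(u+r-\tau,v)-C_1e(u,v)$.

*Proof.* By continuity we may take $u,v,r$ rational. Put $w=u+v+r$ and
$$g=F(u+r,v,w)-F(u+r,v,w-\tau)\ge0.$$
By (4.2), $D(u+r,v)-D(u+r-\tau,v)\ge g-\tau$. So it suffices to prove $g\ge\tau-C_1e(u,v)$.

*Rescaling.* Fix a $\mathbf p_0$-cell, where $\mathbf p_0=(u,v,u+v)$, and an element $(x^0,t^0,b^0)$ of it. On this cell use the bounded coordinates
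$$X=\frac{x-x^0}{\delta^u},\qquad T=\frac{t-t^0}{\delta^v},\qquad B=\frac{b-b^0+(t-t^0)x^0}{\delta^{u+v}},\qquad Y=B+TX.$$
Direct substitution shows that $(\mathbf p_0+\mathbf p)$-closeness of $(x,t,b)$ is the same as $\mathbf p$-closeness of $(X,T,B)$.

Let $h=\delta^r$, and round all four coordinates to $h\mathbb Z$. Let $\mathcal X,\mathcal T,\mathcal P,\mathcal L,\mathcal I$ be the sets of resulting values of $X$, $T$, $(X,Y)$, $(T,B)$ and $(X,Y,T,B)$. Up to bounded multiplicities, their elements correspond to the $(\mathbf p_0+\mathbf p)$-cells meeting our cell, for $\mathbf p=(r,0,0)$, $(0,r,0)$, $(r,0,r)$, $(0,r,r)$ and $(r,r,r)$ respectively.

Write $\asymp$ for equality up to factors $\delta^{o(1)}$. By (4.1) and (4.4),
$$|\mathcal X|\asymp\delta^{-d_x(u,v)},\qquad|\mathcal T|\asymp\delta^{-d_t(u,v)},\qquad|\mathcal I|\asymp\delta^{e_1}|\mathcal L||\mathcal X|\asymp\delta^{e_2}|\mathcal P||\mathcal T|.\tag{4.6}$$
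Regularity is invariant under affine rescaling, and rounding changes its constant by a bounded factor. So $\mathcal T$ is $(s,CC_0)$-regular with $C$ absolute. Take $m$ and $c$ from Lemma 4 for this constant. The cardinality hypothesis of that lemma holds for large $n$.

Put $h'=h^{1-1/m}$, so that $h/h'=\delta^\tau$. By (4.1), a vertical segment of length $h'$ contains at most $\delta^{-g-o(1)}$ points of $\mathcal P$.

*Counting incidences.* Every element of $\mathcal I$ satisfies $|Y-B-TX|\le Ch$. Take a Schwartz function $\varphi\ge0$ with $\varphi\ge1$ on $[-C,C]$ and spectrum in $[-1,1]$. Then
$$|\mathcal I|\le\sum_{(X,Y)\in\mathcal P}\ \sum_{(T,B)\in\mathcal L}\varphi\Big(\frac{Y-B-TX}h\Big),\qquad\varphi\Big(\frac zh\Big)=\frac h{2\pi}\int\hat\varphi(h\xi)e^{i\xi z}d\xi.$$
Split the integral using $\chi(h'\xi)$, where $\chi\in C_c^\infty(\mathbb R)$ equals $1$ on $[-1,1]$.

The low-frequency part of $\varphi(z/h)$ is $O(\delta^\tau(1+|z|/h')^{-2})$. Summing first in $Y$, its contribution is at most $\delta^{\tau-g-o(1)}|\mathcal L||\mathcal X|$.

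For the high-frequency part put $P_X(\xi)=\sum_{Y:(X,Y)\in\mathcal P}e^{i\xi Y}$ and $L_T(\xi)=\sum_{B:(T,B)\in\mathcal L}e^{-i\xi B}$. Its contribution is at most a constant times
$$h\int_{1/h'\le|\xi|\le1/h}\Big|\sum_{X,T}e^{-i\xi XT}P_X(\xi)L_T(\xi)\Big|\,d\xi\lesssim h^c(|\mathcal X||\mathcal T||\mathcal P||\mathcal L|)^{1/2}.$$
Here we used Lemma 4, Cauchy–Schwarz, and Parseval's identity on $[-\pi/h,\pi/h]$.

One of the two contributions is at least $|\mathcal I|/2$ for infinitely many $n$. If it is the low one, (4.6) gives $g\ge\tau-e_1$. If it is the high one, (4.6) gives $e(u,v)\ge2cr$, and then $g\ge0\ge\tau-e(u,v)/(2c)$. ∎

### 4.3. Proof of (4.3)

Let $A$ and $\Phi$ be differentiable at $u_0\in(0,1)$, and put $\beta=A'(u_0)\in[0,1]$. Fix $\varepsilon>0$, with $m,C_1$ from Lemma 6. Fix a large integer $J$ and put $K=J^2$. For all small $r$ we have $u_0+Kr<1$ and
$$A(u+r)-A(u)\ge(\beta-\varepsilon)r\qquad(u_0\le u\le u_0+Kr).\tag{4.7}$$

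Choose $V_0$ attaining the minimum in $\Phi(u_0+Kr)$. For $0\le j\le K$ set
$$U_j=u_0+(K-j)r,\qquad V_j=V_0+jr.$$
Then $V_j\le1-u_0$, so $D(u_0,V_j)\ge\Phi(u_0)$.

Put $\sigma=s(1-\beta+2\varepsilon)$. Call an index $j<K$ *heavy* if $d_t(U_j,V_j)>\sigma r$. If fewer than $J$ heavy indices precede $j$, then repeated use of (4.5) gives
$$\Phi(u_0+Kr)\ge D(U_j,V_j)-\sigma Kr-Jr.\tag{4.8}$$
We claim that some such $j\le K$ satisfies
$$D(U_j,V_j)\ge\Phi(u_0)-r-2C_1mJr.\tag{4.9}$$
If there are fewer than $J$ heavy indices in all, take $j=K$.

Otherwise let $\mathcal U=\{u_0+l\tau:0\le l<mK\}$. For each $u$, telescoping gives
$$\sum_{j<K}\big(d_x(u,V_j)-d_x(u,V_j+r)\big)\le r,$$
and the terms are nonnegative. So one of the first $J$ heavy indices $j$ satisfies
$$\sum_{u\in\mathcal U}\big(d_x(u,V_j)-d_x(u,V_j+r)\big)\le mKr/J=mJr.$$
Telescoping along $m$ progressions of step $r$ gives
$$\sum_{u\in\mathcal U}\big(d_t(u,V_j)-d_t(u+r,V_j)\big)\le mr.$$
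Hence $\sum_{u\in\mathcal U}e(u,V_j)\le2mJr$.

For $u_0\le u\le U_j$ we have $d_t(u,V_j)\ge d_t(U_j,V_j)>\sigma r$. By (4.7), also $d_x(u,V_j)\ge(\beta-\varepsilon)r$. So Lemma 6 applies at $(u,V_j)$. Summing its conclusion over $u\in\mathcal U$ with $u\le U_j-r$ gives
$$D(U_j,V_j)\ge D(u_0+r-\tau,V_j)-2C_1mJr.$$
By (4.2), $D(u_0+r-\tau,V_j)\ge D(u_0,V_j)-r$. This proves (4.9).

Combine (4.8) and (4.9), divide by $Kr$, and let $r\to0$. We get
$$\Phi'(u_0)\ge-\sigma-(2+2C_1m)/J.$$
Letting $J\to\infty$ and then $\varepsilon\to0$ proves (4.3). This completes the proofs of Proposition 5 and Theorem 3. ∎

## 5. The domains

Fix $a\in[\kappa,a_*]$ and put
$$s=\frac\kappa a,\qquad q_0=2+\frac2s,\qquad Q=\frac{4(1-a)}\kappa.$$
Then $0<s\le1$, $4\le q_0\le Q$, and $Q/4+1/s=1/\kappa$. The function $\Psi_a$ equals its first, second and third term on $[2,q_0]$, $[q_0,Q]$ and $[Q,\infty]$ respectively.

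**Positions.** For $j\ge1$ choose an integer $L_j\approx2^{jQ/4}$ and a set $D_j\subset\{0,\dots,L_j-1\}$ with $|D_j|=2^j$ satisfying the inequality in (E1) for $p=Q/2$. For $k\ge0$ put
$$N_k=2^{1+\dots+k},\qquad\ell_k=(L_1\cdots L_k)^{-1},\qquad\theta_k=N_k^{-1/s},\qquad\delta_k=\ell_k\theta_k.$$
Then, for any fixed $C$,
$$N_k=\delta_k^{-\kappa+o(1)},\qquad\delta_{k+1}=\delta_k^{1+o(1)},\qquad C^k=\delta_k^{-o(1)}.\tag{5.1}$$
The *level-$k$ intervals* are the $N_k$ intervals $I=[u_I,u_I+\ell_k]$, where $u_I=\sum_{j\le k}d_j\ell_j$ with $d_j\in D_j$. Each contains $2^{k+1}$ children of level $k+1$. The *gaps* of $I$ are the components of its interior after its children are removed.

**Slopes.** Let $\Theta\subset[0,1]$ be the self-similar set generated by $t\mapsto2^{-1/s}t$ and $t\mapsto1-2^{-1/s}(1-t)$. It is $(s,C_0)$-regular for some $C_0$. After $1+\dots+k$ steps of its construction there are $N_k$ intervals of length $\theta_k$. Match them in increasing order with the level-$k$ intervals, and write $[t_I,t_I+\theta_k]$ for the partner of $I$. The matching respects inclusion.

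**The domain.** Let $\mathsf t(u)=\sup(\{0\}\cup\{t_I:u_I\le u\})$, where $I$ ranges over all levels. This function is nondecreasing and takes values in $\Theta$. It is constant on each gap, on $(-\infty,0)$ and on $(1,\infty)$. In the interior of a level-$k$ interval $I$ it satisfies $t_I\le\mathsf t\le t_I+\theta_k$. Define
$$\gamma(u)=-1+\int_0^u\mathsf t,\qquad\Omega=\{\xi:|\xi_1|<3,\ \gamma(\xi_1)<\xi_2<3\},\qquad z_I=(u_I,\gamma(u_I)).$$
Then $\Omega$ is a convex domain, and for $I$ of level $k$,
$$0\le\gamma(u)-\gamma(u_I)-t_I(u-u_I)\le\delta_k\qquad(u\in I).\tag{5.2}$$

**Its dimension.** The interval $[0,1]$ is covered by the level-$k$ intervals and the closed gaps of intervals of lower level. There are $O(N_k)$ of these, and the arc over each lies in a $2\delta_k$-cap. So $N(\Omega,2\delta_k)\lesssim N_k$.

Conversely, a supporting line passing close to the arc over $[0,1]$ is the graph of an affine function $\lambda\le\gamma$ of bounded slope. Take three consecutive level-$k$ intervals. The values of $\mathsf t$ inside the third exceed those inside the first by at least $\theta_k$. So the nonnegative convex function $\gamma-\lambda$ varies by at least $\delta_k/2$ on one of these two. It follows that, for small $c$, a $c\delta_k$-cap meets only $O(1)$ of the arcs over level-$k$ intervals. Thus $N(\Omega,c\delta_k)\gtrsim N_k$. By (5.1), $\kappa_\Omega=\kappa$.

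## 6. The square function estimate

The digit sets are $\Lambda(Q/2)$ sets. Transversality doubles this exponent in the plane. Fix a constant $C_*$, and for $I$ of level $k$ let
$$R_I=\{z_I+y_1(1,t_I)+y_2(0,1):\ |y_1|\le C_*\ell_k,\ |y_2|\le C_*\delta_k\}.$$

**Proposition 7.** Let $4\le q\le Q$. If $f_I\in L^2$ has spectrum in $R_I$ for each level-$k$ interval $I$, then
$$\Big\|\sum f_I\Big\|_q\le C^{k+1}\Big\|\Big(\sum|f_I|^2\Big)^{1/2}\Big\|_q,$$
with $C$ independent of $k$.

We use a standard transference principle.

**Lemma 8.** Let $2\le p<\infty$, let $L$ be an invertible matrix, and put $P=L[-1,1]^2$ and $P^*=L^{-T}[-1,1]^2$. Suppose finitely many points $z_\nu$ satisfy
$$\Big(\frac1{|P^*|}\int_{P^*}\Big|\sum c_\nu e^{iz_\nu\cdot x}\Big|^pdx\Big)^{1/p}\le\Lambda\|c\|_2\quad\text{for all }c.\tag{6.1}$$
If $g_\nu$ has spectrum in $z_\nu+CP$, then
$$\Big\|\sum g_\nu\Big\|_p\lesssim_{C,p}\Lambda\Big\|\Big(\sum|g_\nu|^2\Big)^{1/2}\Big\|_p\le\Lambda\Big(\sum\|g_\nu\|_p^2\Big)^{1/2}.$$
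Conversely, suppose $\|\sum g_\nu\|_p\le\Lambda(\sum\|g_\nu\|_p^2)^{1/2}$ whenever $g_\nu$ has spectrum in $z_\nu+P$. Then (6.1) holds with constant $O(\Lambda)$.

*Proof.* We may take $L$ to be the identity. Write $g_\nu=e^{iz_\nu\cdot x}h_\nu$, and tile the plane by translates $U$ of $P^*$. For $x\in U$, Sobolev's inequality in the variable $y$ gives
$$\Big|\sum g_\nu(x)\Big|^p\le\sup_{y\in U}\Big|\sum e^{iz_\nu\cdot x}h_\nu(y)\Big|^p\lesssim\sum_{\beta\in\{0,1\}^2}\int_U\Big|\sum e^{iz_\nu\cdot x}\partial^\beta h_\nu(y)\Big|^pdy.$$
Integrate over $x\in U$ using (6.1), which also holds on translates of $P^*$, and sum over $U$. We have $\partial^\beta h_\nu=h_\nu*\partial^\beta\phi$ for one fixed Schwartz function $\phi$. Minkowski's inequality now gives both stated inequalities.

For the converse take $g_\nu=c_\nu e^{iz_\nu\cdot x}\phi_1(x)$, where $\phi_1$ is a fixed Schwartz function with spectrum in $P$ and $|\phi_1|\ge1$ on $P^*$. ∎

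*Proof of Proposition 7.* Put $p=q/2\in[2,Q/2]$. For $J$ of level at most $k$, let $f_J=\sum_{I\subset J}f_I$ and $S_J=(\sum_{I\subset J}|f_I|^2)^{1/2}$. Write $S=S_{[0,1]}$. Call $(J',J'')$ a *separated pair* if $J'$ and $J''$ are distinct, nonconsecutive children of the same interval. We first prove that for every separated pair of level $j\le k$,
$$\|f_{J'}f_{J''}\|_p\le C^k\|S_{J'}S_{J''}\|_p.\tag{6.2}$$

Let $\vartheta=|t_{J'}-t_{J''}|\ge2\theta_j$. For $j\le n\le k$ put
$$P_n=\{y_1(1,t_{J'})+y_2(0,1):\ |y_1|\le\ell_n,\ |y_2|\le\vartheta\ell_n\}.$$
An *$n$-pair* is a pair $\nu=(I',I'')$ of level-$n$ intervals with $I'\subset J'$ and $I''\subset J''$. Put $z_\nu=z_{I'}+z_{I''}$.

For each $k$-pair $\nu$, let $g_\nu$ be any function with spectrum in $z_\nu+P_k$. For an $n$-pair $\nu$, define $g_\nu$ by summing over its descendant $k$-pairs. The slopes over $J'\cup J''$ are within $2\vartheta$ of $t_{J'}$, so this $g_\nu$ has spectrum in $z_\nu+5P_n$.

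Fix an $n$-pair $\nu=(I',I'')$ with $n<k$. Put $e'=\ell_{n+1}(1,t_{I'})$ and $e''=\ell_{n+1}(1,t_{I''})$. Since $|t_{I'}-t_{I''}|\ge\vartheta/2$ and $|t_{I'}-t_{J'}|\le\vartheta/2$, the points of $P_{n+1}$ have bounded coordinates in the basis $e',e''$. By (5.2), the children $\mu$ of $\nu$ satisfy
$$z_\mu=z_\nu+d'e'+d''e''+(0,O(\delta_n)),\qquad(d',d'')\in D_{n+1}\times D_{n+1}.$$
The error lies in a bounded dilate of $P_{n+1}$ if $\delta_n\le\theta_j\ell_{n+1}$, that is, if $L_{n+1}\le\theta_j/\theta_n$. Since $\theta_j/\theta_n\ge2^{(n-j)(n+1)/2}$, this holds once $n-j$ exceeds a constant $n_0$ depending only on $Q$.

Apply (E1) in each variable, together with Minkowski's inequality. This shows that $D_{n+1}\times D_{n+1}$ satisfies (6.1) with $P=[-1,1]^2$ and $\Lambda=O(1)$. So for $n-j>n_0$, Lemma 8 in the basis $e',e''$ gives
$$\|g_\nu\|_p\le C\Big(\sum_\mu\|g_\mu\|_p^2\Big)^{1/2}.$$
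For the at most $n_0+1$ other values of $n$, Cauchy–Schwarz gives the same inequality with constant $2^k$. Iterating, we obtain
$$\Big\|\sum g_\nu\Big\|_p\le C^k\Big(\sum\|g_\nu\|_p^2\Big)^{1/2},$$
where the sums run over all $k$-pairs.

By the converse part of Lemma 8, the points $z_\nu$ satisfy (6.1) with $P=P_k$ and $\Lambda\le C^k$. The product $f_{I'}f_{I''}$ has spectrum in $R_{I'}+R_{I''}\subset z_\nu+CP_k$. The direct part of Lemma 8 now gives (6.2).

We finish with the broad–narrow argument of Bourgain and Guth [BG]. At a given point, separate the largest child term of $f_J$ and its two neighbours from the remaining terms. This gives
$$|f_J|\le3\max_{J'}|f_{J'}|+2^k\max_{(J',J'')}|f_{J'}f_{J''}|^{1/2},$$
with maxima over the children of $J$ and over separated pairs of them. Iterating,
$$\Big|\sum f_I\Big|^q\le C^k\Big(S^q+\sum_{(J',J'')}|f_{J'}f_{J''}|^p\Big),$$
where the sum is over all separated pairs of level at most $k$. Each ordered pair of level-$k$ intervals descends from at most one separated pair. Since $p\ge2$,
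$$\sum(S_{J'}S_{J''})^p\le\Big(\sum S_{J'}^2S_{J''}^2\Big)^{p/2}\le S^q.$$
Integrating and using (6.2) proves the proposition. ∎

## 7. The upper bound: proof of Theorem 1(i)

The following lemma handles the roughness of $\rho$.

**Lemma 9.** Let $\phi$ be concave with $|\phi|\le C$ on an open rectangle $U$. Let $\chi$ be smooth and supported in a compact set $U_0\subset U$, and let $\zeta\in C_c^\infty(\mathbb R)$. Then $v=\chi\cdot\zeta(\phi)$ satisfies $\|v\|_{H^{5/4}}\lesssim1$. The constant depends only on $C$, $U$, $U_0$ and the $C^2$ norms of $\chi$ and $\zeta$.

*Proof.* By mollification we may assume $\phi$ is smooth. Concavity gives $|\nabla\phi|\lesssim1$ on $U_0$ and $|\nabla^2\phi|\lesssim-\Delta\phi$. Integrating by parts against a cutoff, we get $\int_{U_0}|\nabla^2\phi|\lesssim1$. Thus $\|\nabla v\|_\infty+\|\nabla^2v\|_1\lesssim1$, and so
$$\|\nabla v(\cdot+y)-\nabla v\|_2^2\lesssim\min(|y|,1).$$
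Integration against $|y|^{-5/2}dy$ bounds $\nabla v$ in $H^{1/4}$. ∎

Write $(1-\rho)_+^\alpha=\sum_\delta\delta^\alpha m_\delta$, summed over dyadic $\delta\le1$, where $m_\delta=\zeta((1-\rho)/\delta)$ for a suitable $\zeta\in C_c^\infty(\frac12,2)$. By Lemma 9 each $m_\delta$ has an integrable kernel. So for the boundedness assertion it suffices to prove, for small $\delta$,
$$\|\mathcal F^{-1}(m_\delta\hat f)\|_q\lessapprox\delta^{-\Psi_a(q)}\|f\|_q.\tag{7.1}$$
This holds for $q=2$ by Plancherel and for $q=\infty$ by (E3). By interpolation we may assume $q_0\le q\le Q$.

**Removing the polygonal part.** Let $\chi_0\in C_c^\infty(-2,2)$ equal $1$ on $[-\frac32,\frac32]$, and put $\chi(\xi)=\chi_0(\xi_1)\chi_0(\xi_2)$. Replacing the arc over $[0,1]$ by its chord turns $\Omega$ into a polygon, and changes $\rho$ only in the cone over that arc. Since $\chi=1$ near both the arc and the chord, $(1-\chi)m_\delta$ is unchanged for small $\delta$. By (E3) for the polygon, this multiplier has norm $\lessapprox1$. It remains to treat $\chi m_\delta$, which is supported within $O(\delta)$ of the graph of $\gamma$.

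**Decomposition.** Choose $k$ with $\delta_k\le\delta<\delta_{k-1}$. Let $\mathcal E$ be the set of endpoints of all intervals of level at most $k$. The components of $\mathbb R\setminus\mathcal E$ are the interiors of level-$k$ intervals, the gaps of intervals of lower level, and two half-lines.

Take a Whitney cover of $[-2,2]$ by boundedly overlapping intervals $W$, with centres $c_W\in[-2,2]$ and lengths
$$|W|=\tfrac1{10}\big(\delta+\operatorname{dist}(c_W,\mathcal E)\big).$$
Write $\chi_0=\sum\chi_W$, with $\chi_W$ supported in $W$ and $|\chi_W^{(n)}|\lesssim_n|W|^{-n}$. Each component of $\mathbb R\setminus\mathcal E$ meets $O(\log\frac1\delta)$ of the intervals $W$. By (5.1), there are $\lessapprox\delta^{-\kappa}$ of them in all.

Either $|W|\le\delta$, or the doubled interval $2W$ lies in one component of $\mathbb R\setminus\mathcal E$. In both cases the slope $t_W=\mathsf t(c_W)\in\Theta$ satisfies
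$$|\gamma(u)-\gamma(c_W)-t_W(u-c_W)|\le\delta\qquad(u\in2W).\tag{7.2}$$
Let $T_W$ have multiplier $m_W(\xi)=\chi_W(\xi_1)\chi_0(\xi_2)m_\delta(\xi)$, so that $\chi m_\delta=\sum m_W$.

**The square function.** Suppose $W$ meets $(0,1)$. Then it meets either a gap of an interval $I$ of level $j<k$, or the interior of a child of an interval $I$ of level $j=k-1$. Assign $W$ to one such $I$. Then $W$ lies within distance $\delta$ of $I$, and $\delta<\delta_j\le\ell_j$. By (5.2), $m_W$ is supported in $R_I$ for a fixed $C_*$.

Each $I$ receives $O(2^k\log\frac1\delta)$ intervals $W$, and $O(\log\frac1\delta)$ intervals $W$ are unassigned. So the $W$ split into $\lessapprox1$ classes, each of which is a singleton or is assigned injectively to intervals of one level. Proposition 7 and (5.1) give
$$\Big\|\sum T_Wf\Big\|_q\lessapprox\Big\|\Big(\sum|T_Wf|^2\Big)^{1/2}\Big\|_q.\tag{7.3}$$

**The kernels.** Use the coordinates $\xi=(c_W,\gamma(c_W))+|W|\eta_1(1,t_W)+\delta\eta_2(0,1)$. In them $m_W$ is supported in $[-\frac12,\frac12]\times[-C,C]$. By (7.2) and the Lipschitz continuity of $\rho$, the concave function $(1-\rho)/\delta$ is uniformly bounded on $(-1,1)\times(-3C,3C)$. So Lemma 9 bounds $m_W$, as a function of $\eta$, uniformly in $H^{5/4}$.

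Since $T_W=T_WP_W$, Cauchy–Schwarz gives
$$|T_Wf|^2\lesssim w_W*|P_Wf|^2,\qquad w_W(x)=\frac{|W|\delta}{(1+|W||x_1+t_Wx_2|+\delta|x_2|)^{5/2}}.$$
Let $\mathcal Kg=\sup_W|w_W*g|$ and $r=(q/2)'$. For $g\ge0$ we have $\int g\sum|T_Wf|^2\lesssim\int\mathcal Kg\sum|P_Wf|^2$. Duality and (E2) therefore give
$$\Big\|\Big(\sum|T_Wf|^2\Big)^{1/2}\Big\|_q\lesssim\|\mathcal K\|_{r\to r}^{1/2}\|f\|_q.\tag{7.4}$$

**The maximal function.** Summing over $W$ gives $\|\mathcal K\|_{1\to1}\lessapprox\delta^{-\kappa}$.

Next, $w_W$ is dominated by the sum over $n\ge0$ of $2^{-n/2}$ times the $L^1$-normalized indicator of
$$\{x:\ |x_2|\le2^n/\delta,\ \ |x_1+t_Wx_2|\le2^n/|W|\}.$$
Fix $n$ and one of the $O(\log\frac1\delta)$ dyadic sizes of $|W|$. After a dilation and a rotation by a right angle, the supremum of the corresponding averages is dominated by $M_{\delta'}$ for some $\delta\lesssim\delta'\le1$. Theorem 3 gives $\|\mathcal K\|_{1+s\to1+s}\lessapprox1$.

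We have $\frac1r=(1-\frac{q_0}q)+\frac{q_0}q\cdot\frac1{1+s}$. Interpolation yields $\|\mathcal K\|_{r\to r}\lessapprox\delta^{-\kappa(1-q_0/q)}$. Since
$$\frac\kappa2\Big(1-\frac{q_0}q\Big)=\frac\kappa2-\frac{\kappa+a}q=\Psi_a(q),$$
(7.3) and (7.4) prove (7.1). Hence $B_\Omega^\alpha$ is bounded on $L^q$ for all $\alpha>\Psi_a(q)$.

**Sharpness.** By part (ii) there is $a'$ with $\Psi_{a'}\le\alpha_\Omega\le\Psi_a$. At $q=Q$ the last two terms of $\Psi_a$ both equal $\Psi_a(Q)$, so $\Psi_{a'}(Q)\ge\Psi_a(Q)+|a-a'|/Q$. Therefore $a'=a$ and $\alpha_\Omega=\Psi_a$. ∎
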